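# Type I blow-up for the focusing wave equation in the whole energy-subcritical range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, at its blow-up time, every solution of $u_{tt}-\Delta u=|u|^{p-1}u$ with Sobolev-subcritical $p$ blows up at the rate of the ODE $u''=u^p$. This was known only up to the conformal exponent. The proof needs no symmetry, no sign condition and no scale invariance. It also gives the ODE bound at almost every non-characteristic point of the blow-up surface, and a power improvement of the best known bound at every such point. Finally, we prove that global solutions of the focusing Klein–Gordon equation are bounded in the energy space for all subcritical powers.

## 1. Introduction

Let $n\ge2$, $p_c=1+\frac4{n-1}$ and $p_S=1+\frac4{n-2}$, with $p_S=\infty$ if $n=2$. We study real solutions of
$$\Box u:=u_{tt}-\Delta u=f(u),\qquad x\in\mathbb R^n,\tag{1.1}$$
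under the following hypothesis.

**(H)** $f\in C^1(\mathbb R)$ is odd, and there are $z_0>0$ and $1<p\le P<p_S$ such that
$$0<pf(z)\le zf'(z)\le Pf(z)\qquad\text{for }z\ge z_0.$$

The main example is the pure power $|z|^{p-1}z$, with $P=p$. For $1<\ell<p_S$, other examples are $|z|^{\ell-1}z-z$, the functions $|z|^{\ell-1}z\log^a(2+z^2)$ with $a\in\mathbb R$, and the strongly perturbed powers $|z|^{\ell-1}z\,(1+\mu\log^{-a}(2+z^2))$, $a>0$, of [15].

For $0<\tau\le\tau_0:=(z_0/f(z_0))^{1/2}$, define $\psi(\tau)\ge z_0$ by $f(\psi)/\psi=\tau^{-2}$. Up to constants, $\psi(\tau)$ is the size of a solution of $u''=f(u)$ at time $\tau$ before its blow-up. For the pure power, $\psi(\tau)=\tau^{-2/(p-1)}$. With $\partial u=(u_t,\nabla u)$, put
$$\mathcal E_{x_0,T}(\tau)=\frac1{\tau^n\psi(\tau)^2}\int_{B(x_0,\tau)}\big(u^2+\tau^2|\partial u|^2\big)(T-\tau,x)\,dx .$$
This is comparable to the squared $H^1\times L^2$ norm on the unit ball in similarity variables. Blow-up at the *ODE rate*, or of *type I*, means that $\mathcal E$ stays bounded.

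Data in the uniformly local space $\mathcal H=H^1_{\rm ul}\times L^2_{\rm ul}$ give a solution in $\mathcal H$ on a maximal interval $[0,T_*)$. We call $T_*$ the *blow-up time*. Data in $H^1_{\rm loc}\times L^2_{\rm loc}$ give a solution on a maximal domain $\{0\le t<T(x)\}$, where $T$ is 1-Lipschitz if it is finite. A point $x_0$ is *non-characteristic with slope* $\delta\in(0,1)$ if $T(x)\ge T(x_0)-\delta|x-x_0|$ near $x_0$.

### Previous results

For the pure power with $p\le p_c$, Merle and Zaag [14] proved the ODE rate, both at the blow-up time and at non-characteristic points. They used the Lyapunov functional of Antonini and Merle [1]. The nonlinearity $|z|^{\ell-1}z\log^a(2+z^2)$ was treated by Hamza and Zaag [7] for $\ell<p_c$, and by Hamza [4] for $\ell=p_c$ and $a<0$.

For the pure power with $p_c<p<p_S$, the ODE rate was conjectured in [8]. At a non-characteristic point it predicts
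$$\mathcal I(\tau):=\int_{T(x_0)-2\tau}^{T(x_0)-\tau}\int_{B(x_0,T(x_0)-t)}|\partial u|^2\,dx\,dt=O\big(\tau^{\,n-1-\frac4{p-1}}\big),$$
and the exponent lies in $(0,1)$. The known bounds are:

- $\mathcal I=O(1)$, by Killip, Stovall and Vişan [11];
- $\mathcal I=o(1)$, by Hamza and Zaag [6];
- $\mathcal I=O(|\log\tau|^{-N})$ for every $N$, by Hamza and Zaag [8].

Kaabi [10] recently obtained the ODE bound under the assumption that the solution is close to multiples of explicit profiles. To our knowledge, no unconditional bound by a positive power of $\tau$ was known, even at the blow-up time.

### New results

**Theorem 1.** *Assume (H). There are constants $c_0,K>0$, depending only on $n$ and $f$, such that every solution with data in $\mathcal H$ and $T_*<\infty$ satisfies*
$$c_0\le\sup_{x_0\in\mathbb R^n}\mathcal E_{x_0,T_*}(\tau)\le K$$
*for all sufficiently small $\tau$. If $n\in\{2,3\}$ and the data lie in $H^2_{\rm ul}\times H^1_{\rm ul}$, then also*
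$$\|u(T_*-\tau)\|_{L^\infty}=O(\psi(\tau))\qquad\text{as }\tau\to0 .$$

The $L^\infty$ bound fails for $n=3$ and $p=p_S=5$, by the examples of Krieger, Schlag and Tataru [12].

For the rest of the blow-up surface, set
$$\delta_p=\sqrt{1-\frac4{(p+1)^2}}.$$
For example, $\delta_p>\sqrt3/2$ when $p>3$.

**Theorem 2.** *Assume (H), and let $x_0$ be non-characteristic with slope $\delta$. Then $\mathcal E_{x_0,T(x_0)}(\tau)$ is bounded as $\tau\to0$ in each of the following cases.*

*(a) $\delta<\delta_p$.*

*(b) $T$ is differentiable at $x_0$. By Rademacher's theorem, this covers almost every non-characteristic point.*

*(c) $f$ is the pure power, $p_c<p<p_S$, and*
$$n-1-\frac4{p-1}<\sigma_*:=\frac{\delta_p(1-\delta^2)}{\delta_p+\delta}.$$

*If $f$ is the pure power, $p_c<p<p_S$, and the inequality in (c) fails, then $\mathcal I(\tau)=O(\tau^\sigma)$ for every $\sigma<\sigma_*$.*

Thus the rate at the blow-up time is completely determined. We do not prove the ODE bound at non-characteristic points outside (a)–(c), and we do not treat characteristic points.

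**Theorem 3.** *Let $1<p<p_S$. Every solution $(u,u_t)\in C([0,\infty);H^1\times L^2)$ of $\Box u+u=|u|^{p-1}u$ satisfies*
$$\sup_{t\ge0}\|(u,u_t)(t)\|_{H^1\times L^2}<\infty .$$

For $n\ge3$, Cazenave [2] proved this when $p\le n/(n-2)$. Ohta and Todorova [16] obtained it for $p<p_c$. We know of no earlier result for the full range.

### Method

Our method resembles the idea used by Nguyen and Zaag [15] for a strongly perturbed heat equation, which goes back to Hamza and Zaag [5]. When the energy in similarity variables is not monotone, its bad terms are controlled by a second identity, obtained by multiplying the equation by the solution. As in [15], we also measure the solution against the ODE of the full nonlinearity.

We use the second identity with a variable weight, in a cone *wider than the light cone*. It allows us to replace the energy density by
$$\tfrac12|\partial u|^2-F(u)+\lambda\big(u_t^2-|\nabla u|^2+uf(u)\big),\qquad F(z)=\int_0^zf .$$
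For $\frac1{p+1}<\lambda<\frac12$ this expression is coercive. Up to an additive constant, it dominates $\sqrt{1-4\lambda^2}$ times the energy flux $|u_t\nabla u|$. So the energy behaves like a positive quantity that travels at speed at most $1/\delta_p$, and the conformal exponent plays no role. This gives sharp time-averaged bounds (§3).

The usual passage from time averages to fixed times also stops at $p_c$. We replace it by an argument based on the positivity of the flux through null hyperplanes (§4).

## 2. Preliminaries

**Normalisation.** By (H), for $0<\theta\le1$ and $\tau\le\tau_0$,
$$\theta^{-2/(P-1)}\le\frac{\psi(\theta\tau)}{\psi(\tau)}\le\theta^{-2/(p-1)}.\tag{2.1}$$
If $u$ solves (1.1), then $u(\tau t,\tau x)/\psi(\tau)$ solves the equation with nonlinearity
$$f_\tau(z)=\frac{f(\psi(\tau)z)}{f(\psi(\tau))}.$$
The function $g=f_\tau$ is odd, $g(1)=1$, and $pg\le zg'\le Pg$ on $[1,\infty)$. On $[0,1]$,
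$$|g'(z)|=\tau^2|f'(\psi(\tau) z)|\le\max\Big\{P,\ \tau_0^2\max_{[0,z_0]}|f'|\Big\}.$$
Let $G(z)=\int_0^zg$. Integrating these bounds gives a constant $A$, independent of $\tau$, such that
$$\begin{gathered}g(0)=0,\qquad |g'(z)|\le A(1+|z|)^{P-1},\\ A^{-1}|z|^{p+1}-A\le G(z)\le A(1+|z|^{P+1}),\\ (p+1)G(z)-A\le zg(z)\le(P+1)G(z)+A .\end{gathered}\tag{2.2}$$
The function $f$ itself also satisfies (2.2).

**Local theory.** Let $g$ satisfy (2.2). Solutions of $\Box u=g(u)$ are those given by the standard subcritical theory and finite speed of propagation; see [3] and [11, §2]. We use two standard facts about them.

First, $(u,u_t)$ is continuous in time with values in $H^1_{\rm loc}\times L^2_{\rm loc}$. Data of $\mathcal H$-norm at most 1 give a solution on a fixed time interval, on which this norm grows at most by a fixed factor. The interval and the factor depend only on $n,P,A$.

Second, energy and momentum are locally conserved. Write $Q(a,b)=a_tb_t-\nabla a\cdot\nabla b$. For every compactly supported Lipschitz space-time vector field $X$,
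$$\iint\Big[\sum_{\mu=0}^nQ(X^\mu,u)\,\partial_\mu u-(\operatorname{div}_{t,x}X)\big(\tfrac12Q(u,u)+G(u)\big)\Big]=0 .\tag{2.3}$$

Testing the equation with $qu$, where $q\in C_c^2$, gives the second identity:
$$\iint q\,\big(Q(u,u)+ug(u)\big)=\frac12\iint u^2\,\Box q .\tag{2.4}$$
Identities (2.3) and (2.4) are invariant under translations, time reversal and Lorentz transformations.

We write $\mathcal N=|\partial u|^2+|G(u)|$, where $G$ is the primitive of the nonlinearity of the equation under consideration.

## 3. A Lyapunov inequality in wide cones

In this section time is reversed and the vertex is at the origin, so the singularity is approached as $t\downarrow0$. We use only (2.3), (2.4) and the local integrability of $\mathcal N$.

Call $(v,b,\sigma,R_0,R_1)$ *admissible* if $0<v<\delta_p$, $b\ge0$, $\sigma>0$, $1<R_0<R_1$, $bR_1^2<1$, and:

- **(A1)** $b=0$ or $p\ge p_c$;
- **(A2)** $\sigma bR_1<v(1-b-\sigma)$;
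- **(A3)** $|r^{-1}-br|<v(1-b)$ for $R_0\le r\le R_1$.

Except in the pure-power statements of Theorem 2, we need only the admissible choice
$$b=0,\qquad 0<\sigma<1,\qquad 1/v<R_0<R_1 .\tag{3.1}$$

Fix an integer $k\ge\max\{4,\frac{2(p+1)}{p-1}\}$, so that $1-\frac2k\ge\frac2{p+1}$. Let $\zeta$ equal 0 on $(-\infty,0]$ and 1 on $[1,\infty)$, with $\zeta'(\xi)$ a constant multiple of $\xi^k(1-\xi)^k$ on $[0,1]$. Then
$$|\zeta^{(j)}|\le C\zeta^{\frac2{p+1}},\qquad|\zeta^{(j+1)}|\le C(\zeta')^{\frac2{p+1}}\qquad(j=0,1,2).\tag{3.2}$$
Put
$$\rho(r)=\zeta\Big(\frac{R_1-r}{R_1-R_0}\Big),\qquad\omega=\rho+|\rho'|,\qquad a(\tau)=\int_\tau^{2\tau}\!\!\int\omega(|x|/t)\,\mathcal N\,dx\,dt .$$

**Lemma 4.** *Fix admissible parameters and let $g$ satisfy (2.2). Let $u$ solve $\Box u=g(u)$ in an open set containing $\{0<t\le2,\ |x|\le R_1t\}$. Then, for $0<\theta\le\frac12$,*
$$a(\theta)\le C_0\theta^\sigma a(1)+C_\theta .$$
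*The constant $C_0$ depends only on $n,p,P,A$ and the parameters. The constant $C_\theta$ depends in addition on $\theta$.*

*Proof.* Let $\lambda=\frac12\sqrt{1-v^2}$ and $c=\frac12-\lambda$. Then $4c(1-c)=v^2$. Since $v<\delta_p$, we have $\lambda>\frac1{p+1}$.

*Step 1: the identity.* Let $Y=t\partial_t+b\,x\cdot\nabla$. For a compactly supported weight $\phi$, set
$$X=\phi Y,\qquad D=Y\phi+(1-b)\phi,\qquad q=\lambda D+\tfrac{n-1}2\,b\phi .$$
Then $\operatorname{div}X=D+(n+1)b\phi$, and
$$\sum_\mu Q(X^\mu,u)\partial_\mu u=Q(\phi,u)\,Yu+(1-b)\phi u_t^2+b\phi\,Q(u,u).$$
Add (2.3) and (2.4). The terms $b\phi\,Q(u,u)$ cancel, and we obtain
$$\iint\Big[S+D\,(\lambda ug-G)+b\phi\big(\tfrac{n-1}2ug-(n+1)G\big)\Big]=\frac12\iint u^2\Box q,\tag{3.3}$$
where
$$S=Q(\phi,u)\,Yu+(1-b)\phi u_t^2-cD\,Q(u,u).$$

*Step 2: the weight.* Let $r=|x|/t$, $s=\sqrt{t^2-b|x|^2}$ and $\varepsilon=\sqrt{1-bR_1^2}$. For $r\le R_1$ we have $\varepsilon t\le s\le t$. Take
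$$\phi=\eta(t)\,t^{-\sigma}\rho(r)\chi(s),\qquad\chi(s)=\zeta\Big(\frac{2s}{\varepsilon\theta}-1\Big),$$
where $\eta$ is smooth, equals 1 for $t\le1$, and vanishes for $t\ge2$. In the cone, $\chi=1$ for $t\ge\theta$ and $\chi=0$ for $t\le\varepsilon\theta/2$. So $\phi$ has compact support in the domain of $u$.

Write $u_\parallel=\frac x{|x|}\cdot\nabla u$. We have
$$\begin{gathered}Yu=t(u_t+br\,u_\parallel),\qquad Q(r,u)=-\frac{ru_t+u_\parallel}t,\qquad Yr=-(1-b)r,\\ Q(s,u)=\frac{Yu}s,\qquad Ys=\frac{t^2(1-b^2r^2)}s .\end{gathered}$$
Introduce the nonnegative weights
$$w_0=t^{-\sigma}\rho\chi,\qquad w_1=t^{-\sigma}r|\rho'|\chi,\qquad w_2=t^{2-\sigma}s^{-1}\rho\chi',\qquad W=w_0+w_1+w_2 .$$
For $t\le1$, the product rule gives
$$D=(1-b-\sigma)w_0+(1-b)w_1+(1-b^2r^2)w_2,$$
$$S=w_0S_0+w_1S_{1/r,\,br}+w_2S_{br,\,br},$$
with the quadratic forms
$$S_0=(1-b-\sigma)\big[(1-c)u_t^2+c|\nabla u|^2\big]-\sigma br\,u_tu_\parallel,$$
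$$S_{\alpha,\beta}=(u_t+\alpha u_\parallel)(u_t+\beta u_\parallel)-c(1-\alpha\beta)Q(u,u).$$

*Step 3: positivity for $t\le1$.* Since $(1-c)u_t^2+c|\nabla u|^2\ge v|u_tu_\parallel|$, condition (A2) makes $S_0$ positive definite for $r\le R_1$.

If $\kappa=\alpha\beta\in[0,1)$, then
$$S_{\alpha,\beta}=\big(1-c(1-\kappa)\big)u_t^2+(\alpha+\beta)u_tu_\parallel+\big(\kappa+c(1-\kappa)\big)u_\parallel^2+c(1-\kappa)\big(|\nabla u|^2-u_\parallel^2\big).$$
Moreover,
$$4\big(1-c(1-\kappa)\big)\big(\kappa+c(1-\kappa)\big)-(\alpha+\beta)^2=v^2(1-\kappa)^2-(\alpha-\beta)^2 .$$
So $S_{\alpha,\beta}$ is positive definite when $|\alpha-\beta|<v(1-\alpha\beta)$. This holds for $S_{1/r,\,br}$ on the support of $w_1$, by (A3). It holds for $S_{br,\,br}$ because $bR_1<1$.

By compactness in $r$, we get $S\ge c_1W|\partial u|^2$ and $c_1W\le D\le W$, with $c_1>0$ independent of $\theta$. By (2.2),
$$\lambda zg-G\ge\big(\lambda(p+1)-1\big)|G|-C .$$
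If $p\ge p_c$, then $\frac{n-1}2(p+1)\ge n+1$, so $\frac{n-1}2zg-(n+1)G\ge-C$. In view of (A1), the integrand on the left of (3.3) is therefore at least
$$c_2W\mathcal N-CW\qquad(t\le1),$$
with $c_2>0$ independent of $\theta$.

*Step 4: the errors.* For $t\le1$, the function $q$ is a combination of $\rho\chi$, $\rho'\chi$ and $\rho\chi'$, with coefficients that are smooth on the respective supports. Hence (3.2) gives $|\Box q|\le C_\theta W^{2/(p+1)}$. By Young's inequality and (2.2),
$$\tfrac12u^2|\Box q|\le C_\theta\big(W|u|^{p+1}\big)^{\frac2{p+1}}\le\tfrac12c_2W\mathcal N+C_\theta .$$

For $1\le t\le2$ we have $\chi=1$. Thus $|\phi|+|\partial\phi|\le C\omega$ and $|\Box q|\le C\omega^{2/(p+1)}$, with $C$ independent of $\theta$. Both integrands in (3.3) are then bounded in absolute value by $C(\omega\mathcal N+1)$.

Inserting these bounds in (3.3) gives
$$\frac{c_2}2\iint_{t\le1}W\mathcal N\le Ca(1)+C_\theta .$$
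Finally, $W\ge(2\theta)^{-\sigma}\omega$ for $\theta\le t\le2\theta$. ∎

We now iterate the lemma. Set
$$\Phi(\tau)=\tau^{n-1}\psi(\tau)^2,\qquad\nu=n-1-\frac4{P-1}.$$
By (2.1), $\Phi(\theta\tau)\ge\theta^\nu\Phi(\tau)$, and $\Phi(\tau/2)$ is comparable to $\Phi(\tau)$. The condition $P<p_S$ says exactly that $\nu<1$. So we can take $\sigma>\nu$ in (3.1).

**Proposition 5.** *Fix admissible parameters. Let $u$ solve (1.1) in an open set containing $\{0<t\le2\tau_1,\ |x|\le R_1t\}$, where $\tau_1\le\tau_0$. Then*
$$a(\theta\tau)\le C_0\theta^\sigma a(\tau)+C_\theta\Phi(\tau)\qquad(0<\tau\le\tau_1,\ 0<\theta\le\tfrac12).\tag{3.4}$$
*If $\sigma>\nu$, there are $\theta$ and $C_1$, independent of $u$ and $\tau_1$, such that for every integer $j\ge0$,*
$$\frac{a(\tau)}{\Phi(\tau)}\le C_1+2^{-j}\sup_{[\theta\tau_1,\tau_1]}\frac a\Phi\qquad(\theta^{j+1}\tau_1\le\tau\le\theta^j\tau_1).\tag{3.5}$$

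*Proof.* Apply Lemma 4 to $u(\tau t,\tau x)/\psi(\tau)$, with $g=f_\tau$. This rescaling multiplies $\mathcal N$ by $\tau^2\psi(\tau)^{-2}$, so it divides space-time integrals of $\mathcal N$ by $\Phi(\tau)$. This proves (3.4).

If $\sigma>\nu$, fix $\theta$ with $C_0\theta^{\sigma-\nu}\le\frac12$. Then
$$\frac{a(\theta\tau)}{\Phi(\theta\tau)}\le\frac12\,\frac{a(\tau)}{\Phi(\tau)}+C_\theta\theta^{-\nu},$$
and (3.5) follows by induction. ∎

## 4. From time averages to fixed times

Let $Z_r(x)=(-r,r)\times B(x,r)$.

**Lemma 6.** *Let $g$ satisfy (2.2) and let $0<\epsilon\le1$. Suppose that $u$ solves $\Box u=g(u)$ in $Z_{3\epsilon}(0)$ and that $\iint_{Z_{3\epsilon}(0)}\mathcal N\le M$. Then*
$$\int_{B(0,\epsilon/2)}\big(u^2+|\partial u|^2\big)(0,x)\,dx\le C(n,p,P,A,\epsilon,M).$$

*Proof.* All constants below may depend on the listed quantities. Since $P<p_S$, we can fix $\beta$ with
$$\frac{n-2}2<\beta<\frac2{P-1}.$$
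Put $m=1+\beta$ and $\gamma=2m/\beta=2+2/\beta$. Then $\gamma>P+1$.

*Step 1: null hyperplanes.* We claim that
$$\iint_{Z_r(x_1)}|\partial u|^2\le Cr\qquad(|x_1|\le\epsilon,\ 0<r\le\epsilon).\tag{4.1}$$
For a unit vector $e$, let $L=\partial_t+e\cdot\nabla$ and $\ell=t-e\cdot(x-x_1)$. Then $L\ell=0$ and $Q(\ell,u)=Lu$.

Choose $0\le\varphi\in C_c^\infty(Z_{3\epsilon}(0))$ equal to 1 on $Z_{2\epsilon}(0)$. Choose a smooth nondecreasing $h$ with $h'=1$ on $[-2r,2r]$ and $|h|\le3r$. Identity (2.3) with $X=\varphi\,h(\ell)L$ reads
$$\iint\varphi\,h'(\ell)(Lu)^2=\iint h(\ell)\Big[(L\varphi)\big(\tfrac12Q(u,u)+G\big)-Q(\varphi,u)Lu\Big].$$
The potential is absent from the left side; this is the classical null energy condition. The right side is at most $Cr$. Since $|\ell|\le2r$ on $Z_r(x_1)$, we get $\iint_{Z_r(x_1)}(Lu)^2\le Cr$. The sum of $(Lu)^2$ over $e=\pm e_1,\dots,\pm e_n$ is $2nu_t^2+2|\nabla u|^2$. This proves (4.1).

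*Step 2: averages at time 0.* By (4.1) and the Cauchy–Schwarz inequality,
$$\frac r{|Z_r|}\iint_{Z_r(x_1)}|\partial u|\le Cr^{1-n/2}\le Cr^{-\beta}.\tag{4.2}$$
Let $\mu_r$ be the mean of $|u|$ over $Z_r(x_1)$. Poincaré's inequality and (4.2) give $|\mu_{r'}-\mu_r|\le Cr^{-\beta}$ for $r/2\le r'\le r$. Also $\mu_\epsilon\le C$, by (2.2). Summing over dyadic scales gives $\mu_r\le Cr^{-\beta}$. The fundamental theorem of calculus in $t$, together with (4.2), then yields
$$\frac1{|B(x_1,r)|}\int_{B(x_1,r)}|u(0,x)|\,dx\le Cr^{-\beta}.\tag{4.3}$$

*Step 3: an improved Sobolev inequality.* We use Hedberg's argument [9]. Let $d(x)=(\epsilon-|x|)_+$, and let $H$ be the Hardy–Littlewood maximal function of $d^m|\nabla u(0,\cdot)|$.

Let $x\in B(0,\epsilon)$ be a Lebesgue point of $u(0,\cdot)$, and let $r\le d(x)/2$. Then $d\ge d(x)/2$ on $B(x,r)$. Summing Poincaré's inequality over the balls $B(x,2^{-j}r)$ and using (4.3), we get
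$$|u(0,x)|\le Cr\,d(x)^{-m}H(x)+Cr^{-\beta}.$$
Choose $r=\frac12d(x)(1+H(x))^{-1/m}$. This gives $d^\beta|u(0,\cdot)|\le C(1+H)^{\beta/m}$. Raise this to the power $\gamma$ and apply the maximal theorem in $L^2$:
$$\int d^{2m}|u(0,x)|^\gamma dx\le C(1+J),\qquad J:=\int d^{2m}|\partial u(0,x)|^2dx<\infty .\tag{4.4}$$

*Step 4: the energy.* The function
$$E(t)=\int d^{2m}\big(\tfrac12|\partial u|^2-G(u)\big)\,dx$$
is continuous. By (2.3), $E'=-\int u_t\nabla u\cdot\nabla(d^{2m})\,dx$. Hence
$$|E(0)|\le\int_0^\epsilon\big(\epsilon^{-1}|E|+|E'|\big)\,dt\le C .$$
By (2.2), Hölder's inequality and (4.4),
$$J\le C+C\int d^{2m}|u(0,x)|^{P+1}dx\le C+C(1+J)^{(P+1)/\gamma}.$$
Since $P+1<\gamma$, we conclude that $J\le C$. The bound on $u^2$ follows from (4.4). ∎

**Corollary 7.** *Let $R>1$ and $\tau\le\tau_0$. Suppose that $u$ solves (1.1) near the set*
$$\Gamma=\{(t,x):\ \tau/2\le T-t\le2\tau,\ |x-x_0|\le R(T-t)\}$$
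*and that $\iint_\Gamma\mathcal N\le M\Phi(\tau)$. Then $\mathcal E_{x_0,T}(\tau)\le C(n,f,R,M)$.*

*Proof.* The function $u(T-\tau t,x_0+\tau x)/\psi(\tau)$ solves the equation with $g=f_\tau$. It satisfies $\iint\mathcal N\le M$ on $\{\frac12\le t\le2,\ |x|\le Rt\}$. This set is a neighbourhood of $\{1\}\times\overline{B(0,1)}$. Cover the unit ball by finitely many small balls and apply Lemma 6 to each. ∎

## 5. Proof of Theorem 1

**Upper bound.** Fix parameters as in (3.1) with $\sigma>\nu$, and let $\tau_1=\min\{\tau_0,T_*/4\}$. The solution exists on the whole slab $(0,T_*)\times\mathbb R^n$. So Proposition 5 applies to $u(T_*-t,x_0+x)$ for every $x_0$.

The supremum in (3.5) is bounded uniformly in $x_0$, because $(u,u_t)$ is bounded in $\mathcal H$ on $[0,T_*-\theta\tau_1]$. Hence $a(\tau)\le(C_1+1)\Phi(\tau)$ for all small $\tau$, uniformly in $x_0$. Apply this bound at $\tau/2$ and at $\tau$, and use Corollary 7 with $R=R_0$. This gives the upper bound, with $K$ depending only on $n$ and $f$.

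**Lower bound.** This is the usual scaling argument, as in [14]. The function
$$U(t,x)=u(T_*-\tau+\tau t,\tau x)/\psi(\tau)$$
solves $\Box U=f_\tau(U)$ and has blow-up time 1. The squared $\mathcal H$-norm of its data is $\sup_{x_0}\mathcal E_{x_0,T_*}(\tau)$. If this were below a suitable $c_0(n,P,A)$, finitely many applications of the local theory would continue $U$ to time 2. This is a contradiction.

**The $L^\infty$ bound.** Let $n\in\{2,3\}$. Constants may now depend on $u$. Set $\psi(\tau)=z_0$ for $\tau>\tau_0$.

The free evolution of the data is bounded on bounded time intervals, by Sobolev embedding. The operator $\sin(t|\nabla|)/|\nabla|$ has norm at most $t$ on $L^\infty$. Solving Duhamel's equation in $L^\infty$ and using uniqueness, we find a maximal $T'\in(0,T_*]$ such that
$$\Lambda(t)=1+\sup_{0\le s\le t}\frac{\|u(s)\|_\infty}{\psi(T_*-s)}$$
is finite for $t<T'$. If $T'<T_*$, then $\Lambda$ is unbounded on $[0,T')$. It therefore suffices to bound $\Lambda$ on $[0,T')$.

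Fix $x$ and $s<t<T'$. Put
$$\tau=T_*-s,\qquad\varrho=\frac{t-s}\tau\in(0,1),\qquad w(y)=\frac{u(s,x+\tau y)}{\psi(\tau)} .$$
By the upper bound just proved, $\|w\|_{H^1(B(0,1))}\le C$. Also $|f(u)|\le C\tau^{-2}\psi(\tau)(1+|w|^P)$. By the formulas of Poisson and Kirchhoff, the integrand at time $s$ in Duhamel's formula for $u(t,x)$ is at most $C\tau^{-1}\psi(\tau)K_n$ in absolute value, where
$$K_2=\int_{|y|<\varrho}\frac{1+|w|^P}{\sqrt{\varrho^2-|y|^2}}\,dy,\qquad K_3=\frac1\varrho\int_{|y|=\varrho}(1+|w|^P)\,dS .$$

For $n=2$, Hölder's inequality with exponents $3$ and $3/2$, and the embedding $H^1\subset L^{3P}$, give $K_2\le C$.

For $n=3$, extend $w|_{B(0,1)}$ to a function $\tilde w$ with $\|\tilde w\|_{H^1(\mathbb R^3)}\le C$. Integration along rays gives
$$\int_{|y|=\varrho}w^4\,dS\le4\|\tilde w\|_6^3\|\nabla\tilde w\|_2\le C .$$
Since $P<5$, there is $\vartheta\in(0,1)$ with $j:=P-\vartheta<4$. Use $|w|^P\le\Lambda(t)^\vartheta|w|^j$ and Hölder's inequality on the sphere. This gives $K_3\le C\Lambda(t)^\vartheta\varrho^{1-j/2}$.

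In both cases $K_n\le C\Lambda(t)^\vartheta\varrho^{-\kappa}$ for some $\vartheta,\kappa\in[0,1)$. Substitute $\tau=(T_*-t)\xi$, so that $\varrho=1-1/\xi$, and use (2.1):
$$\frac{\|u(t)\|_\infty}{\psi(T_*-t)}\le C+C\Lambda(t)^\vartheta\int_1^\infty\xi^{-1-\frac2{P-1}}\Big(1-\frac1\xi\Big)^{-\kappa}d\xi .$$
The integral converges. Since $\Lambda$ is nondecreasing, $\Lambda\le C+C\Lambda^\vartheta$. Hence $\Lambda$ is bounded. ∎

## 6. Proof of Theorem 2

Move $(T(x_0),x_0)$ to the origin and reverse time. For every $R_1<1/\delta$, the solution is defined near $\{0<t\le2\tau_1,\ |x|\le R_1t\}$ if $\tau_1$ is small.

**(a)** Choose $v\in(\delta,\delta_p)$, and then parameters as in (3.1) with $R_1<1/\delta$ and $\sigma>\nu$. Proposition 5 gives $a=O(\Phi)$, and Corollary 7 concludes.

**(b)** Let $e=\nabla T(x_0)$. The non-characteristic condition gives $|e|\le\delta<1$. Near the origin, the domain of $u$ has the form $\{t+e\cdot x>o(|x|)\}$. Make a Lorentz transformation with
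$$t'=\frac{t+e\cdot x}{\sqrt{1-|e|^2}} .$$
For every $R_1$, we have $t'\ge c(|t|+|x|)$ on $\{t'>0,\ |x'|\le R_1t'\}$, with $c=c(e,R_1)>0$. So the part of this cone near the origin lies in the domain of $u$.

Fix $R>1$ with $R|e|<1$. On $\{|x|\le Rt\}$, the times $t$ and $t'$ are comparable, and $|x'|\le R_0t'$ if $R_0$ is large. Choose parameters as in (3.1), with such an $R_0$ and with $\sigma>\nu$.

The properties used in §3 are Lorentz invariant. So Proposition 5 gives $a'=O(\Phi)$, where $a'$ denotes the quantity $a$ in the new frame. The densities $\mathcal N$ in the two frames are comparable. Hence, for some fixed $i_0$,
$$\int_{\tau/2}^{2\tau}\int_{|x|\le Rt}\mathcal N\le C\sum_{|i|\le i_0}a'(2^i\tau)=O(\Phi(\tau)).$$
Now apply Corollary 7 in the original frame.

**(c) and the last assertion.** Here $P=p$ and $\Phi(\tau)=\tau^\nu$. Let $0<\sigma<\sigma_*$. For $v<\delta_p$ close to $\delta_p$,
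$$\sigma\delta<v(1-\delta^2-\sigma).$$
Take $b=\delta^2$ and $R_0<R_1<1/\delta$, with both radii close to $1/\delta$. Then $bR_1^2<1$, and (A1) holds. Condition (A2) holds because $bR_1<\delta$. Condition (A3) holds because $r^{-1}-br$ vanishes at $r=1/\delta$. So every $\sigma\in(0,\sigma_*)$ belongs to an admissible set of parameters.

If $\nu<\sigma_*$, take $\sigma\in(\nu,\sigma_*)$ and conclude as in (a).

If $\nu\ge\sigma_*$, let $0<\sigma<\sigma'<\sigma_*$. By (3.4) with exponent $\sigma'$,
$$a(\theta\tau)\le C_0\theta^{\sigma'}a(\tau)+C_\theta\tau^\sigma$$
for small $\tau$. The iteration in Proposition 5, with $\tau^\sigma$ in place of $\Phi$, gives $\mathcal I(\tau)\le a(\tau)=O(\tau^\sigma)$. ∎

## 7. Proof of Theorem 3

We first recall Cazenave's time-averaged bound [2], which rests on Levine's concavity argument [13]. Let
$$E=\tfrac12\|u_t\|_2^2+\tfrac12\|u\|_{H^1}^2-\tfrac1{p+1}\|u\|_{p+1}^{p+1}$$
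be the conserved energy, and let $y=\|u\|_2^2$. Then
$$y''=(p+3)\|u_t\|_2^2+(p-1)\|u\|_{H^1}^2-2(p+1)E .\tag{7.1}$$

Suppose that $y>\frac{2(p+1)}{p-1}|E|$ and $y'>0$ at some time. By (7.1), both inequalities persist, and $yy''\ge\frac{p+3}4(y')^2$ from then on. So $y^{-(p-1)/4}$ is positive, concave and strictly decreasing on a half-line, which is impossible. Hence $y$ is bounded.

Integrate (7.1) against translates of a fixed bump function, moving both derivatives onto the bump. Using conservation of energy to control $\|u\|_{p+1}^{p+1}$, we obtain
$$\sup_{t_0\ge2}\int_{t_0-1}^{t_0+1}\int_{\mathbb R^n}\big(|\partial u|^2+u^2+|u|^{p+1}\big)\,dx\,dt<\infty .$$

The function $g(z)=|z|^{p-1}z-z$ satisfies (2.2) for any $P\in(p,p_S)$. Lemma 6 with $\epsilon=\frac13$, applied at every point $(t_0,x_0)$ with $t_0\ge2$, gives
$$\sup_{t\ge2}\|u(t)\|_{H^1_{\rm ul}}<\infty .$$
Now sum Sobolev's inequality over a tiling of $\mathbb R^n$ by unit cubes $\Omega_i$. For $t\ge2$,
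$$\|u(t)\|_{P+1}^{P+1}\le C\sum_i\|u(t)\|_{H^1(\Omega_i)}^{P+1}\le C\|u(t)\|_{H^1}^2 .$$
For every $\epsilon>0$ we have $|u|^{p+1}\le\epsilon|u|^{P+1}+C_\epsilon u^2$. Conservation of energy therefore gives
$$\|u_t\|_2^2+\|u\|_{H^1}^2\le2E+C\epsilon\|u\|_{H^1}^2+C_\epsilon\sup y .$$
Choosing $\epsilon$ small proves the bound for $t\ge2$. On $[0,2]$ it follows from continuity. ∎
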